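\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\MM}{\mathbb M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\bV}{\mathbf V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Nonlinear homogenisation and universality of $\Phi^4_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
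We study Langevin dynamics on the three-dimensional lattice torus of mesh $\eps$ of the form
\[
\partial_t\phi+\eps^{-3/2}\nabla^*V'(\eps^{3/2}\nabla\phi)+\phi=-g\phi^3+C_\eps\phi+\sqrt2\,\xi ,
\]
where $V$ is a fixed even, uniformly convex potential which need not be close to a quadratic one. For every $g>0$ and suitable constants $C_\eps$, we prove that the Gibbs measure and the equilibrium dynamics converge to those of the $\Phi^4_3$ model, with a diffusivity given by a corrector formula. In fact, after a time $|\log\eps|^2$, any solution is with high probability within a positive power of $\eps$ of any solution to the harmonic lattice model driven by the same noise.

The proof builds on the idea of Hairer and Singh of treating homogenisation correctors as additional noises. Here the coefficient field is generated by the noise itself and the reference field is not Gaussian.
\end{abstract}

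\tableofcontents

\section{Introduction}

A central application of the pathwise theories of singular stochastic PDEs \cite{Hai14,GIP15} has been to show that $\Phi^4_3$ describes many weakly interacting systems near criticality. In the systems treated so far, the mechanism that smooths the field is linear, at least up to corrections that vanish in the limit. In a crystal, however, the forces between neighbours are anharmonic, and they remain so when the on-site potential is made weak. Without an on-site potential, it is classical that a free field still emerges at large scales, through homogenisation \cite{NS97,GOS01}. Whether this emergent free field can carry the $\Phi^4_3$ interaction has, to our knowledge, remained open.

In this article we show that it can. We consider real spins on $(\mathbb Z/\eps^{-1}\mathbb Z)^3$ with Hamiltonian
\begin{equation}\label{e:H}
H(s)=\sum_{x\sim y}V(s_x-s_y)+\sum_x\Big(\frac{g\eps}{4}s_x^4+\frac{\eps^2(1-C_\eps)}2s_x^2\Big),
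\end{equation}
where the first sum runs over edges. Let $\nu_\eps$ be the law of $\phi(x)=\eps^{-1/2}s_{x/\eps}$ under the Gibbs measure. With $\bV(p)=\eps^{-3/2}V'(\eps^{3/2}p)$ and $\xi$ a lattice space-time white noise, $\nu_\eps$ is reversible for
\begin{equation}\label{e:main}
\partial_t\phi+\nabla^*\bV(\nabla\phi)+\phi=-g\phi^3+C_\eps\phi+\sqrt2\,\xi .
\end{equation}
Since $\eps^{3/2}\nabla\phi$ is of order one, $\bV$ cannot be replaced by a Taylor polynomial.

For quadratic $V$, convergence of \eqref{e:main} was proved in \cite{HM18}. Weak universality results for $\Phi^4_3$ allow for general on-site potentials \cite{HX18,FG19}, non-Gaussian noise \cite{SX18}, general linear smoothing mechanisms \cite{EX22}, and Kac interactions \cite{GMW25}. Homogenisation was brought into the theory in \cite{HS25,CX24}, for linear operators with deterministic periodic coefficients. Coefficients correlated with the noise were considered in \cite{CS25}, without a homogenisation limit.

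For $g=0$, \eqref{e:H} is the Ginzburg--Landau gradient model. The central limit theorems of \cite{NS97,GOS01} rest on homogenisation of the linearised dynamics, which was made quantitative in \cite{AW22,AD24}. The result closest to ours on this side is that of Deuschel and Rodriguez \cite{DR24}, who showed that in three dimensions the centred square of the field converges to the Wick square of the free field.

\subsection*{Homogenisation with correctors as noises}

Let $X$ solve \eqref{e:main} with $g=C_\eps=0$. To leading order, $\phi-X$ solves the usual remainder equation for $\Phi^4_3$, with the Laplacian replaced by $-\nabla^*a\nabla$, where $a=V''(\eps^{3/2}\nabla X)$. Write $K$ for the corresponding solution operator and $\bar K$ for its homogenised version. There are two obstacles.
\begin{itemize}
\item The renormalised square $X_2$ of $X$ has regularity just below $-1$. On the other hand, $K\psi$ converges to $\bar K\psi$ only in norms with less than one derivative, even for smooth $\psi$.
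\item The field $X$ is not Gaussian, and $K$ is a function of the same noise. There is no Wick calculus, even after conditioning on $a$.
\end{itemize}
The first obstacle is the one met by Hairer and Singh \cite{HS25}. Their solution is to insert the two-scale expansion
\[
K\psi=\bar K\psi+\chi\cdot\nabla\bar K\psi+r
\]
into the fixed point problem and to count the correctors $\chi$ among the noises. The remainder $r$ is small in a norm strong enough for the singular products, and the products involving $\chi$ become part of the model. We follow this idea. The new noises are the flux of the corrector and the product $X_2\chi$, both of which are of order one pointwise and vanish weakly.

\subsection{Application to the anharmonic model}

We do not use the abstract theorems of \cite{HS25}, and argue directly on the lattice in three steps.
\begin{enumerate}
\item We prove $L^p$ gradient estimates for $K$ with a loss $\eps^{-\kappa}$ for every $\kappa>0$. This is a form of large-scale regularity, cf.\ \cite{AL87,AS16,DO20}.
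\item We bound the model with the same loss, and show that it is within a positive power of $\eps$ of the Gaussian one. Both facts come from the Poincar\'e inequality, in the spirit of \cite{LOTT24,HSt24}.
\item These losses rule out a Gronwall argument. We therefore solve the fixed point problem only after adding a large mass, and use the solutions as barriers for the original equation. This resembles the perturbed test function method \cite{Eva89}. The maximum principle for $\Phi^4_3$ was exploited in \cite{MW20}, and its order structure in \cite{GT20}.
\end{enumerate}
Uniform convexity is used throughout. We do not treat infinite volume, nor the initial layer of solutions started out of equilibrium.

\subsection{Structure of the article}

Section~\ref{s:lin} contains the linear estimates and defines the homogenised coefficient. The main results are stated in Section~\ref{s:main}. Section~\ref{s:cor} treats the correctors as noises and derives the two-scale expansion. Section~\ref{s:app} proves convergence of the model, solves the massive problem, and ends with the proof of the main results.

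\subsection{Notation and function spaces}

Let $\eps=2^{-n}$ be small and $\Lambda=(\eps\mathbb Z/\mathbb Z)^3$. Integrals over $\Lambda$ are sums with weight $\eps^3$. We write
\[
f^{\pm j}=f(\cdot\pm\eps e_j),\quad \nabla_jf=\eps^{-1}(f^{+j}-f),\quad\nabla_j^*f=\eps^{-1}(f^{-j}-f),\quad \nabla^*F=\sum_j\nabla_j^*F_j .
\]
Functions such as $\bV$ act componentwise. Set $\tau=|\log\eps|^2$ and $\MM=(\mathbb R/\tau\mathbb Z)\times\Lambda$. The norms $\|\cdot\|_p$, the bilinear pairing $\la f,v\ra=\int fv$ and adjoints all refer to $\MM$. The constants $c,C>0$ may change from line to line.

A \emph{scale} is a power of two in $[\eps,1]$. Expressions such as $\lambda^{1/2}$ are tacitly rounded when used as scales. Fix a smooth $\vartheta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $S_\lambda=\vartheta(\lambda|D_x|)$ for $\lambda>\eps$, $S_\eps=\mathrm{id}$, and $\Pi_\lambda=\vartheta(\lambda^2|D_t|)S_\lambda$. For $f$ on $\Lambda$ and $s>0$, let $\|f\|_{\mathcal C^{-s}}=\max_\lambda\lambda^s\|S_\lambda f\|_{L^\infty(\Lambda)}$. On $\MM$ we use
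\[
\|v\|^+_{\ell,p}=\|v\|_p+\ell\|\nabla v\|_p,\qquad
\|f\|^-_{\ell,p}=\inf\{\|f_0\|_p+\ell^{-1}\|F\|_p:\ f=f_0+\nabla^*F\},
\]
omitting $p$ if $p=\infty$, and $\|v\|_{\cW^p}=\|v\|^+_{1,p}+\|\partial_tv\|^-_{1,p}$. By the discrete Leibniz rule, for $1/r=1/p+1/q$,
\begin{equation}\label{e:prod}
|\la f,v\ra|\le\|f\|^-_{\ell,p}\|v\|^+_{\ell,p'},\quad
\|fv\|^\pm_{\ell,r}\lesssim\|f\|^\pm_{\ell,p}\|v\|^+_{\ell,q},\quad
\|fv\|_{\cW^r}\lesssim\|f\|_{\cW^p}\|v\|_{\cW^q}.
\end{equation}
Splitting $1-\Pi_\mu=(1-S_\mu)+(S_\mu-\Pi_\mu)$ gives, for $\mu\le\lambda$,
\begin{equation}\label{e:high}
\|(1-\Pi_\mu)v\|_p\lesssim\mu\big(\|\nabla v\|_p+\lambda\|\partial_tv\|^-_{\lambda,p}\big).
\end{equation}

Borrowing from random matrix theory, we write $A\prec B$ if $\|A\|_{L^p(\Omega)}\le C_{\kappa,p}\eps^{-\kappa}B$ for all $\kappa>0$ and $p<\infty$, uniformly in $\eps$ and in all scales and points involved. When a function ranges over a ball, the supremum over the ball is taken before the moments. In particular, $\|Of\|\prec B\|f\|$ is a bound on the random operator norm of $O$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\eps^k)$ for every $k$.

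Note that $\tau\prec1$ and that the number of scales is $\prec1$. All random fields whose pointwise moments we estimate are H\"older continuous in time, with norm $\prec\eps^{-C}$. A union bound over a fine grid therefore turns pointwise bounds $\prec B$, with $B\ge\eps^C$, into bounds on the supremum. We use this without comment.

\section{Parabolic Operators, Resolvents and Homogenisation}\label{s:lin}

The following is in force throughout.

\begin{assumption}\label{ass}
The function $V\in C^3(\mathbb R)$ is even, $0<a_-\le V''\le a_+<\infty$, and $V'''$ is bounded.
\end{assumption}

\subsection{The free dynamics}

Let $\nu^0$ be the Gibbs measure for $g=C_\eps=0$. It is invariant for
\begin{equation}\label{e:free}
\partial_tX+\nabla^*\bV(\nabla X)+X=\sqrt2\,\xi .
\end{equation}
The difference of two solutions solves a linear equation with conductances in $[a_-,a_+]$. By the maximum principle, the solution map $\mathcal S$ from time $-\tau/2$ to time $\tau/2$ contracts $L^\infty(\Lambda)$ by the factor $e^{-\tau}$. From now on, $X$ is the pathwise solution started from the fixed point of $\mathcal S$. It is a function on $\MM$. By uniqueness, its law is invariant under translations of $\MM$, lattice isometries, and $X\mapsto-X$. We set
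\[
a_j=V''(\eps^{3/2}\nabla_jX),\qquad \cL_\ell=\partial_t+\nabla^*a\nabla+\ell^{-2},\qquad K_\ell=\cL_\ell^{-1},\qquad K=K_1,
\]
the inverse being taken on $\MM$. We also set $\sigma^2=\int\phi(0)^2\,d\nu^0$ and
\[
X_0=1,\qquad X_1=X,\qquad X_2=X^2-\sigma^2,\qquad X_3=X^3-3\sigma^2X .
\]

Let $\delta$ denote the derivative with respect to $\sqrt2\,\xi$ in a direction $h$, which always ranges over the unit ball of $L^2(\MM)$. By the implicit function theorem, $X$ is a $C^1$ function of the driving Brownian paths, and
\begin{equation}\label{e:delta}
\delta X=Kh,\qquad|\delta a|\lesssim\eps^{3/2}|\nabla\delta X|,\qquad\delta K_\ell=-K_\ell\nabla^*\delta a\,\nabla K_\ell .
\end{equation}
The Gaussian Poincar\'e inequality in $L^p(\Omega)$ gives
\begin{equation}\label{e:SG}
\delta F\prec B\quad\Longrightarrow\quad F-\E F\prec B .
\end{equation}

\begin{lemma}\label{l:wick}
One has $\|S_\lambda X_k\|_\infty\prec\lambda^{-k/2}$ for $k\le3$. Moreover, $\|X_k\|^-_\lambda\prec\lambda^{-k/2}$ for $k\le2$, and $\|X_3\|^-_\lambda\prec\lambda^{-1}\eps^{-1/2}$.
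\end{lemma}

\begin{proof}
Each block $f_\mu=(S_\mu-S_{2\mu})f$ equals $\nabla^*F_\mu$ with $F_\mu=\nabla(\nabla^*\nabla)^{-1}f_\mu$, and $\|F_\mu\|_\infty\lesssim\mu\|f_\mu\|_\infty$. Hence $\|f\|^-_\lambda\lesssim\sum_{\mu\le\lambda}(\mu/\lambda)\|S_\mu f\|_\infty$, and for each $k$ the first bound implies the second.

Suppose first that $X$ is replaced by a time-independent sample of $\nu^0$. The Hessian of its Hamiltonian on $L^2(\Lambda)$ is at least $a_-\nabla^*\nabla+1$. The Bakry--\'Emery criterion and \cite{AS94} give, for $2\le p<\infty$,
\[
\|F-\E F\|_{L^p(\nu^0)}\lesssim_p\big\|\,\|\partial F\|_{H^{-1}(\Lambda)}\big\|_{L^p(\nu^0)},
\]
where $\partial F$ is the $L^2(\Lambda)$-gradient. For $1\le k\le3$, the variable $F=S_\lambda X_k(x)$ is centred and $\partial F=kX_{k-1}\psi$, with $\psi$ the kernel of $S_\lambda$ centred at $x$. The Leibniz rule and $L^{6/5}\subset H^{-1}$ give
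\[
\|f\psi\|_{H^{-1}}\lesssim\|f\|^-_\lambda\big(\|\psi\|_{L^{6/5}}+\lambda\|\psi\|_{L^2}+\lambda\|\nabla\psi\|_{L^{6/5}}\big)\lesssim\lambda^{-1/2}\|f\|^-_\lambda .
\]
The claim for $\nu^0$ follows by induction on $k$.

Now let $\phi_0\sim\nu^0$ be independent of $\xi$. Then $\mathcal S\phi_0\sim\nu^0$ and $\|X(\tau/2)-\mathcal S\phi_0\|_{L^\infty}\le2e^{-\tau}\|\mathcal S\phi_0-\phi_0\|_{L^\infty}$. Since $e^{-\tau}$ is smaller than every power of $\eps$, the bounds pass to $X(\tau/2)$, and to all times by stationarity.
\end{proof}

\subsection{Resolvent estimates}

All results of this subsection hold for $K_\ell^*$ as well, with the same proofs. For $z=(t,x)$ let $\la z\ra_\ell=1+|x|/\ell+|t|/\ell^2$, with distances taken on $\MM$. Given $p\le q$, set $s=5(1/p-1/q)$. We start with deterministic bounds.

\begin{lemma}\label{l:det}
\begin{enumerate}
\item[(i)] $K_\ell$ preserves positivity, $K_\ell1=\ell^2$, and $\|K_\ell\|_{p\to p}\le\ell^2$. If $s\le2$, then $\|K_\ell\|_{p\to q}\lesssim\ell^{2-s}|\log\eps|$.
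\item[(ii)] If $v=K_\ell(f+\nabla^*F)$ and $\rho=\la\cdot-z\ra_\ell^k$ with $k\ge0$, then
$\ell^{-1}\|\rho v\|_2+\|\rho\nabla v\|_2\lesssim_k\ell\|\rho f\|_2+\|\rho F\|_2$.
\item[(iii)] For $1<p\le2$, one has $\|\nabla K_\ell\|_{p\to p}+\|K_\ell\nabla^*\|_{p'\to p'}\lesssim\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) One has $K_\ell f(t)=\int_0^\infty e^{-r/\ell^2}U_{t,t-r}f(t-r)\,dr$, where the evolution operators $U$ are doubly stochastic. Nash's inequality bounds their kernels by $C(1+(\eps^2+r)^{-3/2})$. By interpolation, their norms from $L^p(\Lambda)$ to $L^q(\Lambda)$ are $\lesssim1+(\eps^2+r)^{-3s/10}$. Now apply Young's inequality in time, with exponent $(1-s/5)^{-1}$ for the kernel.

(ii) Replace $\rho$ by the comparable weight $(A+\la\cdot-z\ra_\ell)^k$ and test the equation with $\rho^2v$. For $A$ large, the terms with derivatives of $\rho$ are absorbed by the energy and the mass.

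(iii) We may assume $f\ge0$, so that $v=K_\ell f\ge0$. Testing with $v^{p-1}$ gives
\[
\int|\nabla_jv|^2(v+v^{+j})^{p-2}\lesssim\|f\|_p\|v\|_p^{p-1}.
\]
By H\"older's inequality, $\|\nabla v\|_p^2\lesssim\|f\|_p\|v\|_p\le\ell^2\|f\|_p^2$. The other bound is dual to this one for $K_\ell^*$.
\end{proof}

By (i), $\|\delta X\|_{10}\lesssim|\log\eps|$. Bounding $\nabla$ by $C/\eps$, we obtain
\begin{equation}\label{e:da10}
\|\delta a\|_{10}\lesssim\eps^{1/2}|\log\eps| .
\end{equation}
This crude estimate is enough to start homogenisation. For a scale $\lambda>\eps$ put
\[
B_0=\lambda^{-2}K_\lambda,\qquad B_1=\lambda^{-1}K_\lambda\nabla^*a,\qquad\mathring B_i=B_i-\E B_i .
\]
For $2\le p<\infty$ these operators are bounded on $L^p$ by Lemma~\ref{l:det}, and for $\mu\le\lambda$,
\begin{equation}\label{e:smooth}
\|(1-\Pi_\mu)B_i\|_{p\to p}+\|B_0(1-\Pi_\mu)\|_{p\to p}\lesssim(\mu/\lambda)^{c},\qquad c=c(p)>0 .
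\end{equation}
Indeed, for $p=2$ this follows from \eqref{e:high}, Lemma~\ref{l:det}(ii) and the equation, used for $K_\lambda$ and $K_\lambda^*$. For $p>2$, interpolate with the bound on $L^{2p}$.

\begin{lemma}\label{l:conc}
For $2\le p<\infty$ there is $c>0$ such that $\|\mathring B_0\|_{p\to p}+\|\mathring B_1\Pi_{\lambda/2}\|_{p\to p}\prec(\eps/\lambda)^c$.
\end{lemma}

\begin{proof}
We may assume that $L=\lambda/\eps$ is large. Let $\mu=\lambda L^{-1/100}$. By \eqref{e:smooth} it suffices to bound $\Pi_\mu\mathring B_i\Pi_\mu$. Its kernel is $b-\E b$, where $b(z,z')=\la\pi_z,B_i\pi_{z'}\ra$ and $\pi_z$ is the kernel of $\Pi_\mu$ centred at $z$. (For $i=1$, $\pi_{z'}$ is multiplied by a basis vector.) Lemma~\ref{l:det}(ii) gives
\[
|b(z,z')|\lesssim\mu^{-5}\la z-z'\ra_\lambda^{-10}\lesssim\lambda^{-5}L^{0.05}\la z-z'\ra_\lambda^{-10}.
\]
By \eqref{e:delta}, $\delta b=\la G',\delta a\,G\ra$ with $G'=\lambda^{-1}\nabla K^*_\lambda\pi_z$. Here $G=-\lambda^{-1}\nabla K_\lambda\pi_{z'}$ if $i=0$, and $G=\pi_{z'}-\nabla K_\lambda\nabla^*a\pi_{z'}$ if $i=1$. The energy estimate gives $\|GG'\|_1\lesssim\mu^{-5}$. Bounding each gradient by $C/\eps$ gives $\|GG'\|_\infty\lesssim L^3\mu^{-10}$. By \eqref{e:da10},
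\[
|\delta b|\le\|\delta a\|_{10}\|GG'\|_{10/9}\prec\eps^{1/2}\mu^{-11/2}L^{3/10}\lesssim\lambda^{-5}L^{-0.145}.
\]
By \eqref{e:SG}, the same bound holds for $b-\E b$. The geometric mean of the two bounds is at most $\lambda^{-5}L^{-0.04}\la z-z'\ra_\lambda^{-5}$, and Schur's test concludes.
\end{proof}

\begin{proposition}\label{p:grad}
For $1<p\le q\le\infty$ with $s\le1$,
\[
\|\nabla K_\ell\|_{p\to q}+\|K_\ell\nabla^*\|_{p\to q}\prec\ell^{1-s},\qquad\|\nabla K_\ell\nabla^*\|_{p\to p}\prec1 .
\]
\end{proposition}

\begin{proof}
We first show that $\|\nabla K_\ell\|_{p\to p}\prec\ell$ for $2<p<\infty$. Fix a small $\kappa>0$ and set $\lambda_0=\eps^{1-\kappa}$. With overwhelming probability, the norms in Lemma~\ref{l:conc} are at most $\eps^{c\kappa/2}$ for all $\lambda\ge\lambda_0$. We work on this event. Let $\|f\|_p=1$, $v=K_\ell f$ and
\[
\omega=\max_{\lambda\ge\lambda_0}\lambda^{-1}\|(1-\Pi_\lambda)v\|_p .
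\]
For $\lambda\ge\lambda_0$, put $y=\Pi_\lambda v$. Summing Bernstein's inequality over the scales above $\lambda$, and using $\|v\|_p\le\ell$, gives
\begin{equation}\label{e:bern}
\|\nabla y\|_p+\lambda\|\partial_ty\|_p\lesssim\ell+\omega|\log\eps| .
\end{equation}
Since $B_0y=y-\lambda^2B_0\partial_ty-\lambda B_1\nabla y$, we have
\[
\mathring B_0v=\mathring B_0(v-y)-\lambda^2\mathring B_0\partial_ty-\lambda\mathring B_1\Pi_{\lambda/2}\nabla y .
\]
Also, $v-B_0v=K_\lambda(f-\ell^{-2}v)$ has norm at most $2\min(\lambda^2,\ell^2)$. Therefore
\[
\|v-(\E B_0)v\|_p\lesssim\lambda\big(\ell+\eps^{c\kappa/2}|\log\eps|\,\omega\big).
\]

By \eqref{e:smooth}, we can fix a dyadic $\theta\le1/2$, independent of $\eps$ and $\lambda$, with $\|(1-\Pi_{2\theta\lambda})\E B_0\|_{p\to p}\le1/2$. By stationarity, $\E B_0$ is a convolution. Hence $v'=(1-\Pi_{\theta\lambda})v$ satisfies
\[
v'=(1-\Pi_{2\theta\lambda})(\E B_0)v'+(1-\Pi_{\theta\lambda})\big(v-(\E B_0)v\big),
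\]
so that $\|v'\|_p\lesssim\|v-(\E B_0)v\|_p$. The scales above $\theta$ contribute $O(\ell)$ to $\omega$. It follows that $\omega\lesssim\ell+\eps^{c\kappa/2}|\log\eps|\,\omega$, and so $\omega\lesssim\ell$. Using \eqref{e:bern} at $\lambda_0$,
\[
\|\nabla v\|_p\lesssim\ell|\log\eps|+\eps^{-1}\lambda_0\,\omega\lesssim\eps^{-\kappa}\ell .
\]
Off the event we use $\|\nabla v\|_p\lesssim\ell^2/\eps$. This proves the claim.

Together with Lemma~\ref{l:det}(iii) and duality, this gives the first bound for $p=q<\infty$. The resolvent identity yields
\begin{equation}\label{e:dyadic}
K_\ell=K_\eps+\sum_{\eps<\lambda\le\ell}3\lambda^{-2}K_\lambda K_{\lambda/2}.
\end{equation}
Placing one gradient on each factor gives the second bound for $p<\infty$.

For bounded data, $K_\ell(f+\nabla^*F)$ and its gradient are Lipschitz in time with constant $\eps^{-C}$. Their suprema are thus at most $\eps+C\eps^{-C/p}$ times their $L^p$ norms, where the additive $\eps$ is harmless. Taking $p$ large settles the case $p=q=\infty$. Finally, the case $p<q$ follows from \eqref{e:dyadic}, using Lemma~\ref{l:det}(i) for the factor without a gradient.
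\end{proof}

We shall mostly use the following consequences, valid for $1<p\le\infty$:
\begin{equation}\label{e:schauder}
\|K_\ell f\|^+_{\ell,p}\prec\ell^2\|f\|^-_{\ell,p},\qquad
\|K_\ell f\|_{\cW^p}\prec\ell^{-1}\|f\|^-_{1,p},\qquad
\|K_\ell f\|_\infty\prec\ell^{3/2}\|f\|^-_{\ell,10}.
\end{equation}
By interpolation with \eqref{e:da10}, we also have
\begin{equation}\label{e:da}
\|\delta X\|_{10}+\|\nabla\delta X\|_{10/3}\prec1,\qquad\|\delta a\|_2\prec\eps^{3/2},\qquad\|\delta a\|_5\prec\eps .
\end{equation}

\subsection{Correctors and the homogenised coefficient}

Define
\[
\chi_i=-K\nabla^*(ae_i),\qquad E_i=e_i+\nabla\chi_i,\qquad \bar a_\eps=\E[e_1\cdot aE_1].
\]
This is a finite volume version of the formula for the diffusivity in \cite{GOS01}. The adjoint correctors are defined with $K^*$ in place of $K$. They give the same $\bar a_\eps$, because $\la f,Kf\ra=\la f,K^*f\ra$ for $f=\nabla^*(ae_1)$.

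\begin{lemma}\label{l:cor}
One has $\|\chi_i\|_\infty\prec\eps$ and $\|E_i\|_\infty\prec1$, and likewise for the adjoint correctors. There exists $\bar a\in[a_-,a_+]$ such that $\bar a_\eps-\bar a\prec\eps$.
\end{lemma}

\begin{proof}
The bound on $E_i$ follows from Proposition~\ref{p:grad}. Moreover,
\begin{equation}\label{e:dchi}
\delta\chi_i=-K\nabla^*(\delta a\,E_i),
\end{equation}
so $\|\delta\chi_i\|_\infty\prec\eps$ by \eqref{e:da} and Proposition~\ref{p:grad} with $p=5$. Since $\int\chi_i=0$, the field $\chi_i$ is centred, and \eqref{e:SG} applies.

Testing the equation for $\chi_1$ with $\chi_1$ gives $\bar a_\eps=\E[E_1\cdot aE_1]+\E\chi_1^2\ge a_-$. By Cauchy--Schwarz, $\bar a_\eps^2\le a_+\bar a_\eps$.

To compare $\eps$ with $\eps/2$, transport the objects at mesh $\eps/2$ to mesh $\eps$ by setting
\[
X'(t,x)=2^{-1/2}X^{(\eps/2)}(t/4,x/2),\qquad \chi_1'(t,x)=2\chi_1^{(\eps/2)}(t/4,x/2).
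\]
These solve the same equations as $X$ and $\chi_1$, on a larger torus and with mass $1/4$. Couple the two noises so that they agree on $(-1,0)\times(-\frac12,\frac12)^3$. On this set, $(\partial_t+\nabla^*\tilde a\nabla)(X-X')=X'/4-X$ for some $\tilde a$ with values in $[a_-,a_+]$. Caccioppoli's inequality and Lemma~\ref{l:wick} give $\nabla(X-X')\prec\eps^{-1/2}$ in $L^2$ of a fixed smaller cylinder. Hence $a-a'\prec\eps$ in the same norm. Next,
\[
(\partial_t+\nabla^*a\nabla)(\chi_1-\chi_1')=\chi_1'/4-\chi_1-\nabla^*\big((a-a')E_1'\big).
\]
Caccioppoli's inequality now gives $E_1-E_1'\prec\eps$ in $L^2$ of a still smaller cylinder. By stationarity, $\bar a_\eps-\bar a_{\eps/2}\prec\eps$, which is summable over dyadic $\eps$.
\end{proof}

\section{Main Results on the Anharmonic $\Phi^4_3$ Model}\label{s:main}

From now on, a bar denotes an object associated with the harmonic potential $\bar V(s)=\bar as^2/2$ and the \emph{same} noise $\xi$. Thus $\bar K_\ell=(\partial_t+\bar a\nabla^*\nabla+\ell^{-2})^{-1}$. Since $\bar V$ satisfies Assumption~\ref{ass}, every bound proved for $V$ also holds for $\bar V$.

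Fix $g>0$ and $\fm\in\mathbb R$. Let $G$ be the kernel of $(\bar a\nabla^*\nabla+1)^{-1}$ on $\Lambda$. The harmonic model is \eqref{e:main} with potential $\bar V$ and the standard counterterm
\[
\bar C_\eps=3gG(0)-6g^2\int_\Lambda G^3-\fm .
\]
Up to a rescaling of the field and of time, this is the usual lattice $\Phi^4_3$ model. We quote two facts about it.

\begin{enumerate}
\item[(F1)] By Bauerschmidt and Dagallier \cite{BD24}, for all $g>0$ and $\fm\in\mathbb R$, one has
$\mathrm{Ent}_{\bar\nu_\eps}(F^2)\le C\int\|\partial F\|_{L^2(\Lambda)}^2\,d\bar\nu_\eps$, with $C$ independent of $\eps$.
\item[(F2)] Identify $\phi$ with $\eps^3\sum_x\phi(x)\delta_x$. Then $\bar\nu_\eps$ converges weakly on $\mathcal D'(\mathbb T^3)$ to the $\Phi^4_3$ measure with stiffness $\bar a$, coupling $g$ and mass parameter $\fm$. The stationary dynamics converge in law to the stationary dynamical $\Phi^4_3$ model. See \cite{HM18}, combined with tightness \cite{GH21}, global existence \cite{MW17} and uniqueness of the invariant measure \cite{HSc22}.
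\end{enumerate}

For the anharmonic model, set $\alpha=\E[X_2\,KX_2]$ and $\beta=\E[X\,KX_3]$. These are constants by stationarity. Define
\begin{equation}\label{e:C}
C_\eps=\bar C_\eps+3g(\sigma^2-\bar\sigma^2)-9g^2(\alpha-\bar\alpha)-6g^2(\beta-\bar\beta).
\end{equation}

\begin{theorem}\label{t:main}
Let $V$ satisfy Assumption~\ref{ass}, and let $g>0$, $\fm\in\mathbb R$ and $\kappa>0$. There exist $c,C>0$ with the following property. Let $\phi$ solve \eqref{e:main} with the constant \eqref{e:C}, and let $\bar\phi$ solve the harmonic model with the same noise. Suppose that both start at time $-\frac12|\log\eps|^2$, from arbitrary initial conditions. Then
\[
\mathbb P\Big(\sup_{t\in[0,1]}\|\phi(t)-\bar\phi(t)\|_{\mathcal C^{-1/2-\kappa}}>\eps^c\Big)\le C\eps^c .
\]
\end{theorem}

\begin{corollary}\label{c:main}
The Gibbs measures $\nu_\eps$ converge weakly to the $\Phi^4_3$ measure in \textup{(F2)}. The stationary solutions of \eqref{e:main} converge in law, in $C([0,1],\mathcal D'(\mathbb T^3))$, to the corresponding stationary dynamical $\Phi^4_3$ model.
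\end{corollary}

\begin{remark}
The limit depends on $V$ only through $\bar a$, and the coupling constant and noise strength are unchanged. The counterterm, in contrast, depends on the microscopic law. The constant $\beta$ has no counterpart in the Gaussian theory, where the first and third chaoses are orthogonal. We show that $\sigma^2\prec\eps^{-1}$ and $\alpha,\beta\prec1$, but we do not compute finer asymptotics.
\end{remark}

\section{Homogenisation and Correctors as Noises}\label{s:cor}

\subsection{A weak topology on noises}

The letters $\varphi,\psi$ now denote plane waves $e^{i(\omega t+k\cdot x)}$ on $\MM$, with $|k|_\infty\le\pi/\eps$. The \emph{wavelength} of such a wave is $(1+|k|+|\omega|^{1/2})^{-1}$.

\begin{definition}
Given a quantity, let $\mu\le1$ be the smallest of the resolvent scales and wavelengths on which it depends. It is \emph{moderate} if it is $\prec\mu^{-C}$, and \emph{negligible} if it is $\prec\eps^c\mu^{-C}$, for some $c,C>0$ independent of these parameters. We write $A\simeq B$ if $A-B$ is negligible.

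A random field $\Theta$ is a \emph{noise} if $\|\Theta\|^-_\lambda\prec\lambda^{-1/2}$ for all $\lambda$. For two noises, $\Theta\sim\bar\Theta$ means that $\la\Theta,\varphi\ra\simeq\la\bar\Theta,\varphi\ra$. We write $v\approx\bar v$ in $\cW^p$ if both functions are moderate in $\cW^p$ and $\|v-\bar v\|_p\simeq0$.
\end{definition}

\begin{lemma}\label{l:weak}
\begin{enumerate}
\item[(a)] If $\Theta\sim\bar\Theta$ and $v\approx\bar v$ in $\cW^1$, then $\la\Theta,v\ra\simeq\la\bar\Theta,\bar v\ra$.
\item[(b)] If $v,\bar v$ are moderate in $\cW^2$ and $\la\varphi,v\ra\simeq\la\varphi,\bar v\ra$, then $v\approx\bar v$ in $\cW^2$. If $O,\bar O$ and their adjoints are moderate from $L^2$ to $\cW^2$, and $\la\varphi,O\psi\ra\simeq\la\varphi,\bar O\psi\ra$, then $\|O-\bar O\|_{2\to2}\simeq0$.
\item[(c)] If $\max_{\lambda\le\ell}\lambda^{-1/2}(\|K_\lambda f\|_\infty+\|\bar K_\lambda\bar f\|_\infty)$ is moderate and $\la\varphi,K_\ell f\ra\simeq\la\varphi,\bar K_\ell\bar f\ra$, then $\|K_\ell f-\bar K_\ell\bar f\|_\infty\simeq0$.
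\end{enumerate}
The conclusions are uniform over any family of functions for which the hypotheses are uniform.
\end{lemma}

\begin{proof}
For any scale $\lambda$, \eqref{e:high} gives $\|(1-\Pi_\lambda)v\|^+_{\lambda,p}\lesssim\lambda\|v\|_{\cW^p}$. The range of $\Pi_\lambda$ is spanned by $O(\tau\lambda^{-5})$ plane waves of wavelength $\gtrsim\lambda$. In each case we obtain, by pathwise estimates, a bound $\prec\mu^{-C}(\lambda^{1/4}+\eps^c\lambda^{-C})$. It then suffices to take for $\lambda$ a small power of $\eps$.

For (a), the difference is at most
\[
\|\Pi_\lambda(\Theta-\bar\Theta)\|_\infty\|v\|_1+\|\Theta-\bar\Theta\|^-_\lambda\|(1-\Pi_\lambda)v\|^+_{\lambda,1}+\|\bar\Theta\|^-_\lambda\|v-\bar v\|^+_{\lambda,1}.
\]
For (b), inserting $\Pi_\lambda$ in front of $v-\bar v$, or on both sides of $O-\bar O$, costs $\lambda\mu^{-C}$. For (c), let $\lambda'=\min(\ell,\lambda^{1/2})$ and write
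\[
K_\ell f=K_{\lambda'}f+(\lambda'^{-2}-\ell^{-2})K_\ell K_{\lambda'}f .
\]
With \eqref{e:schauder}, this gives $\|(1-\Pi_\lambda)K_\ell f\|_\infty\prec\mu^{-C}\lambda^{1/4}$, and likewise for $\bar K_\ell\bar f$.
\end{proof}

\subsection{The corrector noises}

Let $q_{ij}=e_j\cdot(aE_i-\bar ae_i)$. The next two propositions, and their proofs, also hold for $K^*$ and the adjoint correctors.

\begin{proposition}\label{p:noise}
The fields $q_{ij}$ and $X_2\chi_i$ are noises, with $q_{ij}\sim0$ and $X_2\chi_i\sim0$.
\end{proposition}

\begin{proof}
Both are $\prec1$ in $L^\infty$, by Lemmas~\ref{l:wick} and~\ref{l:cor}. Replacing $X$ by its reflection in the $i$th coordinate reflects $\chi_i$ and changes its sign. Hence $\E[X_2\chi_i]=0$, and $\E q_{ij}=0$ for $j\ne i$. By permutation symmetry, $\E q_{ii}=\bar a_\eps-\bar a\prec\eps$.

By \eqref{e:dchi} and \eqref{e:da}, $\|\delta\chi_i\|^+_{1,2}\prec\eps^{3/2}$. Thus $\|\delta q_{ij}\|_2\prec\eps^{3/2}$ and
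\[
\|\delta(X_2\chi_i)\|_2\le2\|X\chi_i\|_\infty\|\delta X\|_2+\|X_2\|_\infty\|\delta\chi_i\|_2\prec\eps^{1/2}.
\]
We conclude by \eqref{e:SG}.
\end{proof}

\begin{proposition}\label{p:twoscale}
Let $v=\bar K\psi$. Then $K\psi=v+\sum_i\chi_i\nabla_iv+r$ with $\|r\|^+_{1,2}\simeq0$. Consequently $\|K_\ell-\bar K_\ell\|_{2\to2}\simeq0$, and
\begin{equation}\label{e:replace}
\la y,X_2K\psi\ra\simeq\la y,X_2\bar K\psi\ra\qquad\text{whenever $y$ is moderate in $\cW^2$.}
\end{equation}
\end{proposition}

\begin{proof}
We sum over repeated indices. The Leibniz rule reads
\begin{equation}\label{e:leib}
\cL_\ell(yf)=f\cL_\ell y+y\,\partial_tf+(a_j\nabla_jy)^{-j}\nabla_j^*f+\nabla_j^*(a_jy^{+j}\nabla_jf).
\end{equation}
Apply it with $y=\chi_i$ and $f=\nabla_iv$, and use $\cL_1v=\psi+\nabla^*((a-\bar a)\nabla v)$. This gives
\[
-\cL_1r=q_{ij}^{-j}\,\nabla_j^*\nabla_iv+\chi_i\,\partial_t\nabla_iv+\nabla_j^*(a_j\chi_i^{+j}\nabla_j\nabla_iv).
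\]
Since $v$ is a bounded multiple of $\psi$, its derivatives are moderate. The last two terms are therefore negligible in $\|\cdot\|^-_{1,2}$, as $\chi_i\prec\eps$. For the first term we use duality. If $\|f\|^-_{1,2}\le1$, then $(K^*f)\nabla_j^*\nabla_iv$ is moderate in $\cW^1$. Its pairing with $q_{ij}^{-j}\sim0$ is negligible by Lemma~\ref{l:weak}(a), uniformly in $f$. This proves the bound on $r$.

It follows that $\la\varphi,K\psi\ra\simeq\la\varphi,\bar K\psi\ra$, so $\|K-\bar K\|_{2\to2}\simeq0$ by Lemma~\ref{l:weak}(b). Let $m=\ell^{-2}-1$ and $J_\ell=1-mK_\ell=(1+mK)^{-1}$, so that $\|J_\ell\|_{2\to2}\le2$. Then
\begin{equation}\label{e:mass}
K_\ell=J_\ell K=KJ_\ell=K-mKJ_\ell K,\qquad K_\ell-\bar K_\ell=J_\ell(K-\bar K)\bar J_\ell ,
\end{equation}
which gives the claim for $K_\ell$.

Finally, the difference of the two sides of \eqref{e:replace} is $\la X_2\chi_i,y\nabla_iv\ra+\la X_2,yr\ra$. The first term is negligible because $X_2\chi_i\sim0$. The second is negligible by \eqref{e:prod} and $\|X_2\|_1^-\prec1$.
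\end{proof}

\begin{lemma}\label{l:X}
\begin{enumerate}
\item[(a)] $\|S_\lambda(X-\bar X)\|_\infty\prec\eps^c\lambda^{-C}$. In particular $X\sim\bar X$. Moreover, $\la X_2,\varphi\ra\simeq\la\bar X_2,\varphi\ra$.
\item[(b)] If $\Theta\sim\bar\Theta$ and $v\approx\bar v$ in $\cW^2$, then $\|K_\ell(\Theta v)-\bar K_\ell(\bar\Theta\bar v)\|_2\simeq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Proposition~\ref{p:twoscale} gives $\delta X\approx\delta\bar X$ in $\cW^2$. So $y=S_\lambda(\delta X-\delta\bar X)$ satisfies $\|y\|_2\prec\eps^c$ and $\|\partial_ty\|_2\prec\lambda^{-1}$. Since
\[
\|y\|_\infty^2\lesssim\lambda^{-3}\|y\|_2\big(\|y\|_2+\|\partial_ty\|_2\big),
\]
the first claim follows from \eqref{e:SG}. Next, $\delta\la X_2,\varphi\ra=2\la X,\varphi\,\delta X\ra\simeq\delta\la\bar X_2,\varphi\ra$ by Lemma~\ref{l:weak}(a). The means of $X_2$ and $\bar X_2$ are smaller than any power of $\eps$, by the proof of Lemma~\ref{l:wick}. Apply \eqref{e:SG} again.

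(b) Apply Lemma~\ref{l:weak}(a) to $vK_\ell^*f\approx\bar v\bar K_\ell^*f$ in $\cW^1$, for $\|f\|_2\le1$.
\end{proof}

\section{Application to the $\Phi^4_3$ Equation}\label{s:app}

Besides $X$, $X_2$ and the corrector noises, the model consists of
\[
T_\ell=K_\ell X_3,\qquad Z_\ell=XT_\ell-\beta,\qquad P_\ell=K_\ell\big(X_2T_\ell-(3\alpha+2\beta)X\big).
\]

\subsection{Bounds on the model}

Let $[y]$ be the spatial H\"older seminorm of exponent $1/2$, taken uniformly in time. The norm $\|y\|^\circ_\ell=\|y\|_\infty+\ell^{1/2}[y]$ is submultiplicative, and $\|y\|_\ell^\circ\lesssim\|y\|^+_\ell$. We have
\begin{equation}\label{e:Xprod}
\|Xy\|^-_\ell\prec\ell^{-1/2}\|y\|^\circ_\ell .
\end{equation}
To see this, write $y=S_\ell y+\sum_{\lambda<\ell}y_\lambda$ with $y_\lambda=(S_\lambda-S_{2\lambda})y$. Then $\|S_\ell y\|^+_\ell\lesssim\|y\|_\infty$ and $\|y_\lambda\|^+_\lambda\lesssim\lambda^{1/2}[y]$. Now use $\|Xy_\lambda\|^-_\ell\le\|Xy_\lambda\|^-_\lambda$, \eqref{e:prod} and Lemma~\ref{l:wick}.

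\begin{proposition}\label{p:bounds}
For all scales $\lambda\le\ell$,
\[
\|T_\ell\|^\circ_\ell\prec\ell^{1/2},\qquad\|\nabla T_\ell\|_\infty\prec\eps^{-1/2},\qquad\|K_\lambda(X_2T_\ell)\|_\infty\prec\lambda\ell^{1/2},\qquad\|P_\ell\|^+_\ell\prec\ell^{3/2}.
\]
Moreover, $\alpha,\beta\prec1$ and $Z_\ell$ is a noise.
\end{proposition}

\begin{proof}
Put $P^0_\ell=K_\ell(X_2T_\ell)$. Lemma~\ref{l:wick}, \eqref{e:prod} and \eqref{e:schauder} give $\alpha\prec1$, as well as the crude bounds $\|T_\ell\|^+_\ell\prec\ell\eps^{-1/2}$ and $\|P_\ell^0\|^+_\ell\prec\ell^2\eps^{-1/2}$. This proves the bound on $\nabla T_\ell$. By \eqref{e:da10}, it also gives
\begin{equation}\label{e:crude}
\|\nabla^*(\delta a\nabla T_\ell)\|^-_{\ell,10}\prec\ell^{-1},\qquad\|\nabla^*(\delta a\nabla P^0_\ell)\|^-_{\ell,10}\prec1 .
\end{equation}
Next, for every $f$,
\begin{equation}\label{e:fdX}
\|K_\ell(f\,\delta X)\|^+_{\ell,10}+\ell^{1/2}\|K_\ell(f\,\delta X)\|_\infty\prec\ell^2\|f\|^-_\ell .
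\end{equation}
Indeed, if $f=f_0+\nabla^*F$, then $f\delta X=f_0\delta X+\nabla^*(F\delta X)-F_j^{-j}\nabla_j^*\delta X$. By \eqref{e:da}, the first two terms are covered by \eqref{e:schauder} with $p=10$. The last term is $\prec\|F\|_\infty$ in $L^{10/3}$. It is covered by Lemma~\ref{l:det}(i) with $s=1$ and $s=3/2$, and by Proposition~\ref{p:grad} with $s=1$.

Both $T_\ell$ and $P_\ell^0$ are odd in $X$, hence centred. We have
\begin{equation}\label{e:dT}
\delta T_\ell=K_\ell\big(3X_2\,\delta X-\nabla^*(\delta a\nabla T_\ell)\big).
\end{equation}
By \eqref{e:crude} and \eqref{e:fdX}, $\|\delta T_\ell\|^+_{\ell,10}\prec\ell$ and $\|\delta T_\ell\|_\infty\prec\ell^{1/2}$. So $\|T_\ell\|_\infty\prec\ell^{1/2}$ by \eqref{e:SG}. It follows that the increment $T_\lambda-T_{\lambda/2}=3\lambda^{-2}K_\lambda T_{\lambda/2}$ is $\prec\lambda^{1/2}$ in $\|\cdot\|^+_\lambda$. Summing over scales gives
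\[
[T_\ell]\prec1,\qquad\|T_\ell-T_\lambda\|^+_\lambda\prec\ell^{1/2}.
\]
By \eqref{e:Xprod}, $XT_\ell$ is a noise and $\|XT_\ell\|^-_\ell\prec1$. In particular $\beta\prec1$.

Similarly,
\[
\delta P^0_\ell=K_\ell\big(2XT_\ell\,\delta X+X_2\,\delta T_\ell-\nabla^*(\delta a\nabla P_\ell^0)\big),
\]
where $\|X_2\delta T_\ell\|^-_{\ell,10}\prec1$. By \eqref{e:schauder}, \eqref{e:crude} and \eqref{e:fdX}, $\|\delta P_\ell^0\|_\infty\prec\ell^{3/2}$. Hence $\|P^0_\ell\|_\infty\prec\ell^{3/2}$. The identity $K_\lambda(X_2T_\ell)=P_\lambda^0+K_\lambda(X_2(T_\ell-T_\lambda))$ now gives the third bound.

Finally, \eqref{e:dyadic} gives $\|\nabla K_\ell f\|_\infty\prec\sum_{\lambda\le\ell}\lambda^{-1}\|K_\lambda f\|_\infty$, so $\|\nabla P_\ell^0\|_\infty\prec\ell^{1/2}$. Since $\|K_\ell X\|^+_\ell\prec\ell^{3/2}$, the bound on $P_\ell$ follows.
\end{proof}

\subsection{Convergence of the renormalised model}

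In the next statement, $X_2$ acts by multiplication.

\begin{proposition}\label{p:words}
The operators $K_\ell X_2K_{\ell'}$ and $K_\ell(X_2K_\ell X_2-\alpha)K_{\ell'}$ differ from their barred versions by operators of negligible norm on $L^2$.
\end{proposition}

\begin{proof}
By \eqref{e:mass}, these operators are polynomials in $J_\ell$, $J_{\ell'}$, $KX_2K$ and $K(X_2KX_2-\alpha)K$, with moderate coefficients. We may thus take $\ell=\ell'=1$. By Lemma~\ref{l:weak}(b), it suffices to compare matrix elements.

Let $v=\bar K\psi$ and $v^*=\bar K^*\varphi$, which are bounded multiples of plane waves. By \eqref{e:replace}, its adjoint version and Lemma~\ref{l:X}(a),
\[
\la\varphi,KX_2K\psi\ra\simeq\la K^*\varphi,X_2v\ra\simeq\la v^*,X_2v\ra\simeq\la v^*,\bar X_2v\ra .
\]
This settles the first operator. With Lemma~\ref{l:weak}(b) and \eqref{e:mass}, it also shows that
\begin{equation}\label{e:half}
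K_\lambda(X_2v)\approx\bar K_\lambda(\bar X_2v),\qquad K^*(X_2v^*)\approx\bar K^*(\bar X_2v^*)\qquad\text{in }\cW^2 .
\end{equation}

For the second operator, set $A_\lambda=\la X_2v^*,K_\lambda(X_2v)\ra$. Two applications of \eqref{e:replace} give $\la\varphi,KX_2KX_2K\psi\ra\simeq A_1$. Also, $\alpha\la\varphi,K^2\psi\ra\simeq\alpha\la v^*,v\ra$. It remains to prove
\begin{equation}\label{e:goal}
A_1-\bar A_1\simeq(\alpha-\bar\alpha)\la v^*,v\ra .
\end{equation}

Let $\mu$ be the smaller of the two wavelengths. Put $y=K_\lambda(X_2v)$ and $y^*=K_\lambda^*(X_2v^*)$. Both are $\prec\lambda\mu^{-1}$ in $\|\cdot\|^+_\lambda$. By \eqref{e:prod} at scale $\lambda$ and \eqref{e:da},
\[
\delta A_\lambda=2\la X,(v^*y+vy^*)\delta X\ra-\la\nabla y^*,\delta a\nabla y\ra\prec\lambda^{1/2}\mu^{-C}.
\]
To compute the mean, let $Y=K_\lambda X_2$, so that $\|Y\|^+_\lambda\prec\lambda$. By \eqref{e:leib}, $\|\cL_\lambda(Yv-y)\|^-_\lambda\prec\mu^{-C}$. Hence $\|Yv-y\|^+_\lambda\prec\lambda^2\mu^{-C}$, and $A_\lambda-\la X_2Y,v^*v\ra\prec\lambda\mu^{-C}$. With the constant $\alpha_\lambda=\E[X_2Y]$, we obtain from \eqref{e:SG} that
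\[
A_\lambda-\alpha_\lambda\la v^*,v\ra\prec\lambda^{1/2}\mu^{-C}.
\]
The same holds with bars. On the other hand, $A_1-A_\lambda=(\lambda^{-2}-1)\la K^*(X_2v^*),K_\lambda(X_2v)\ra$, to which \eqref{e:half} applies. Altogether,
\[
A_1-\bar A_1-(\alpha_\lambda-\bar\alpha_\lambda)\la v^*,v\ra\prec\mu^{-C}\big(\lambda^{1/2}+\eps^c\lambda^{-C}\big).
\]
Taking $\varphi=\psi=1$ and expectations shows that $\alpha_\lambda-\bar\alpha_\lambda$ may be replaced here by $\alpha-\bar\alpha$. Choosing for $\lambda$ a small power of $\eps$ gives \eqref{e:goal}.
\end{proof}

\begin{proposition}\label{p:model}
One has $\|T_\ell-\bar T_\ell\|_\infty\simeq0$, $Z_\ell\sim\bar Z_\ell$ and $\|P_\ell-\bar P_\ell\|_\infty\simeq0$.
\end{proposition}

\begin{proof}
Since $\|\delta a\nabla T_\ell\|_2\prec\eps$, \eqref{e:dT} shows that $\delta T_\ell-3K_\ell X_2Kh$ is negligible in $\cW^2$. By Proposition~\ref{p:words}, $\delta T_\ell\approx\delta\bar T_\ell$ in $\cW^2$. Both fields are centred, so \eqref{e:SG} gives $\la\varphi,T_\ell\ra\simeq\la\varphi,\bar T_\ell\ra$. The first claim follows from Lemma~\ref{l:weak}(c) and Proposition~\ref{p:bounds}.

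By what we just proved and Lemma~\ref{l:weak}(a),
\[
\delta\la\varphi,Z_\ell\ra=\la\varphi,T_\ell\,\delta X\ra+\la X,\varphi\,\delta T_\ell\ra\simeq\delta\la\varphi,\bar Z_\ell\ra .
\]
Moreover, $\E Z_\ell=\E[X(T_\ell-T_1)]=-(\ell^{-2}-1)\tau^{-1}\E\la X,KT_\ell\ra$. Since $KT_\ell\approx\bar K\bar T_\ell$ in $\cW^1$, we get $\E Z_\ell\simeq\E\bar Z_\ell$. The second claim follows from \eqref{e:SG}.

Finally, $\|\delta a\nabla P_\ell\|_2\prec\eps^{3/2}$. Thus, up to a term that is negligible in $L^2$,
\[
\delta P_\ell=2K_\ell(Z_\ell\,\delta X)+3K_\ell(X_2K_\ell X_2-\alpha)Kh .
\]
Lemma~\ref{l:X}(b) and Proposition~\ref{p:words} give $\|\delta P_\ell-\delta\bar P_\ell\|_2\simeq0$. Both fields are centred, and we conclude as for $T_\ell$.
\end{proof}

\subsection{A massive fixed point problem}

Write $C_\eps=3g\sigma^2-\gamma$ and $\gamma=3g^2(3\alpha+2\beta)+\fm_\eps$. The choice \eqref{e:C} says precisely that $\fm_\eps$ is the same for both models. Since $\bar\sigma^2=G(0)$ and $\int G^3\lesssim|\log\eps|$, we have $\fm_\eps,\gamma\prec1$. Define
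\[
\cN(w)=\cL_1w+\nabla^*Q(\nabla w)+g\big(X_3+3X_2w+3Xw^2+w^3\big)+\gamma(X+w),
\]
where $Q(p)=\bV(\nabla X+p)-\bV(\nabla X)-ap$. Note that $Q(0)=0$ and $|Q'(p)|\lesssim\eps^{3/2}|p|$.

On a subinterval of $[-\tau/2,\tau/2]$, the field $X+w$ solves \eqref{e:main} with an additional forcing $f$ if and only if $\cN(w)=f$. The \emph{comparison principle} holds: if $\cN(w)\le\cN(W)$ on $[t_0,t_1]$ and $w(t_0)\le W(t_0)$, then $w\le W$ on $[t_0,t_1]$. Indeed, $W-w$ is a supersolution of a linear equation with positive conductances and a bounded potential.

Given a scale $\ell$ and a bounded function $u$, let $m=\ell^{-2}-1$ and consider on $\MM$ the problem
\begin{equation}\label{e:massive}
\cN(w)=m(u-w).
\end{equation}
With $v=mK_\ell u$ and $w=v-gT_\ell+z$, it is equivalent to
\begin{equation}\label{e:fix}
z=3g^2P_\ell-K_\ell\big(3gX_2(v+z)+3gXw^2+gw^3+\gamma w+\fm_\eps X+\nabla^*Q(\nabla w)\big).
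\end{equation}

\begin{proposition}\label{p:fix}
Fix $\theta>0$. Let $M\ge\eps^{-\theta}$, and let $\ell$ be a scale with $\eps^{3/2}M^{13/8}\le\ell\le M^{-5/4}$. With overwhelming probability, \eqref{e:massive} has a solution $w=\Psi(u)$ for every $u$ with $\|u\|_\infty\le M$, such that
\begin{equation}\label{e:first}
\|w\|_\infty\le3M,\qquad\|w-K_\ell(mu-gw^3)\|_\infty\le M^{2/5}.
\end{equation}
The map $\Psi$ is continuous for the supremum norm and has relatively compact range in $C(\MM)$.
\end{proposition}

\begin{proof}
We solve \eqref{e:fix} in the ball $\|z\|^+_\ell\le M$. There, $\|v\|^+_\ell+\|w\|_\ell^\circ\prec M$ and $\|\nabla w\|_\infty\prec M/\ell+\eps^{-1/2}$. The terms $P_\ell$ and $\fm_\eps K_\ell X$ are $\prec\ell^{3/2}$ in $\|\cdot\|_\ell^+$. For the other terms, \eqref{e:prod}, \eqref{e:schauder} and \eqref{e:Xprod} give the following bounds in $\|\cdot\|^+_\ell$, in the sense of $\prec$, after applying $K_\ell$:
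\[
\begin{array}{c|ccccc}
&X_2(v+z)&Xw^2&w^3&\gamma w&\nabla^*Q(\nabla w)\\\hline
\text{size}&\ell M&\ell^{3/2}M^2&\ell^2M^3&\ell^2M&\eps^{3/2}M^2/\ell+\eps^{1/2}\ell\\
\text{Lipschitz constant in }z&\ell&\ell^{3/2}M&\ell^2M^2&\ell^2&\eps^{3/2}M/\ell+\eps
\end{array}
\]
The cubic term has size $\prec M^{1/2}$, and all others have size $\prec M^{3/8}$. All Lipschitz constants are $\prec M^{-1/2}$. As $M\ge\eps^{-\theta}$, the map is w.o.p.\ a contraction of the ball, uniformly in $u$. This gives $\Psi$, its continuity and \eqref{e:first}. By \eqref{e:massive}, the range of $\Psi$ is uniformly Lipschitz in time, hence relatively compact.
\end{proof}

Our first use of $\Psi$ is to produce barriers which bring solutions down from infinity.

\begin{lemma}\label{l:down}
Fix $\theta\in(0,1/2)$. With overwhelming probability, the following hold for every interval $[t_0,t_1]\subset[-\tau/2,1]$ and every $w$ with $|\cN(w)|\le1$ on it.
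\begin{enumerate}
\item[(i)] If $M\in[\eps^{-\theta},4\eps^{-0.51}]$ is a power of two and $|w(t_0)|\le M/2$, then $|w|\le3M/4$ on $[t_0,t_1]$ and $|w|\le M/4$ on $[t_0+1,t_1]$.
\item[(ii)] Whatever the value of $w(t_0)$, one has $|w|\le\eps^{-\theta}$ on $[t_0+\tau/8,t_1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\ell$ be the largest scale not exceeding $M^{-5/4}$. Since $0.51<12/23$, Proposition~\ref{p:fix} applies. Let $u$ be constant in space, with values in $[M/8,2M/3]$ and $|\partial_tu|\le M$. Choose it equal to $2M/3$ at $t_0$, and to $M/8$ at distance at least $1$ from $t_0$. Put $W=\Psi(u)$.

We have $u-mK_\ell u=K_\ell(u+\partial_tu)=O(1)$. By \eqref{e:first},
\[
u-W=gK_\ell(W^3)+O(M^{2/5}).
\]
This first gives $|u-W|\lesssim M^{1/2}$, so $W\ge M/16$. By positivity of $K_\ell$, it then gives $u-W\gtrsim M^{1/2}$. Thus $\cN(W)=m(u-W)\ge1$ and $W(t_0)\ge M/2$. By comparison, $w\le W\le u$. The lower bound follows in the same way from $\Psi(-u)$.

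(ii) At a spatial maximum of $w$, one has $\partial_tw\le1-w-g(X+w)^3+C_\eps(X+w)$. Recall that $X\prec\eps^{-1/2}$ and $C_\eps\prec\eps^{-1}$. So, w.o.p., the right hand side is at most $-gw^3/2$ whenever $w\ge\eps^{-0.51}$. Arguing likewise at minima, we get $|w(t_0+1)|\le\eps^{-0.51}$. Now apply (i) $O(|\log\eps|)$ times.
\end{proof}

Next we compare the two models, with an accuracy better than the inverse mass.

\begin{proposition}\label{p:transfer}
There exists $\theta_1\in(0,1/10]$ such that, for $\ell=\eps^{\theta_1}$ and $M=\ell^{-1/100}$, the following holds with overwhelming probability. For all $u$ with $\|u\|_\infty\le M$,
\[
\|\Psi(u)-\bar\Psi(u)\|_\infty\le\ell^{9/4},\qquad\|\bar\Psi(u)-m\bar K_\ell u\|_\infty\le1 .
\]
\end{proposition}

\begin{proof}
For any $\theta_1\le1/10$, the contribution of $Q$ to \eqref{e:fix} is $\prec\ell^3$. The table above gives $\|z\|^+_\ell\prec\ell M$, and then
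\[
\|z+3gK_\ell(X_2v)\|^+_\ell\prec\ell^{3/2}M^2 .
\]
In particular $\|w-v\|^\circ_\ell\prec\ell^{1/2}$, whose barred version implies the second claim. We also get
\[
\|w^2-v^2+2gT_\ell v\|^\circ_\ell\prec\ell M^2,\qquad\|w^3-v^3\|_\infty\prec\ell^{1/2}M^2 .
\]
Insert these approximations into \eqref{e:fix}, and use $\gamma=9g^2\alpha+6g^2\beta+\fm_\eps$. Up to an error $\prec\ell^{5/2}M^2$ in $L^\infty$, we find that $\Psi(u)$ equals
\begin{multline*}
v-gT_\ell+3g^2P_\ell-3gK_\ell(X_2v)+9g^2K_\ell(X_2K_\ell X_2-\alpha)v\\
+K_\ell\big(6g^2Z_\ell v-3gXv^2-gv^3-\fm_\eps(X+v)\big).
\end{multline*}
The same holds with bars.

We claim that each term differs negligibly in $L^\infty$ from its barred version, uniformly in $u$. For $T_\ell$ and $P_\ell$ this is Proposition~\ref{p:model}. By Proposition~\ref{p:twoscale}, $v\approx\bar v$ in $\cW^2$. Both functions are moderate in $\cW^\infty$, so the same relation holds for their squares and cubes. The remaining differences are therefore negligible in $L^2$: use Proposition~\ref{p:words} for the first line, and Lemma~\ref{l:X}(b) with $Z_\ell\sim\bar Z_\ell$ and $X\sim\bar X$ for the second. Each of these terms has the form $K_\ell f$ with $\|f\|^-_1$ moderate. Since $\|K_\lambda f\|_\infty\prec\lambda\|f\|^-_1$, Lemma~\ref{l:weak}(c) proves the claim.

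Thus $\|\Psi(u)-\bar\Psi(u)\|_\infty\prec\ell^{5/2}M^2+\eps^c\ell^{-C}$, where $c$ and $C$ do not depend on $\theta_1$. Choose $\theta_1$ so small that $\eps^c\ell^{-C}\le\ell^3$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $\ell$ and $M$ from Proposition~\ref{p:transfer}, rounded to powers of two. Set $\eta=\ell^{1/4}$, $t_0=-\tau/4$ and $I=[t_0,1]$. Let $\bar\phi^\pm$ solve the harmonic model on $I$ with the additional constant forcing $\pm\eta$, starting from the constant $\pm\eps^{-1}$. Write
\[
w=\phi-X,\qquad\bar w=\bar\phi-\bar X,\qquad\bar w^\pm=\bar\phi^\pm-\bar X .
\]
By Lemma~\ref{l:down}(ii), for every $\theta>0$ one has w.o.p.
\begin{equation}\label{e:apriori}
|w|,|\bar w|\le\eps^{-\theta}\ \text{ on }I,\qquad|\bar w^\pm|\le\eps^{-\theta}\ \text{ on }[0,1].
\end{equation}

\emph{Step 1: trapping the anharmonic solution.} We claim that, w.o.p.,
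\begin{equation}\label{e:sandwich}
\bar w^--\eta\le w\le\bar w^++\eta,\qquad\bar w^-\le\bar w\le\bar w^+\qquad\text{on }I .
\end{equation}
The second pair of inequalities is the comparison principle for $\bar\cN$. We prove the upper bound on $w$; the lower bound is symmetric.

For $y\in C(\MM)$, let $u[y]$ equal $M/4$ outside $I$, and equal $y+\eta/m$ truncated to $[-M,M]$ on $I$. By Schauder's theorem and Proposition~\ref{p:fix}, the map $y\mapsto\bar\Psi(u[y])$ has a fixed point $\bar W$. Let $u=u[\bar W]$. Since $u=M/4$ on $[t_0-1,t_0)$, we have $m\bar K_\ell u(t_0)=M/4+O(1)$. By Proposition~\ref{p:transfer},
\[
M/5\le\bar W(t_0)\le M/3 .
\]
As long as $|\bar W|\le M-1$ on $I$, the truncation is inactive and $\bar\cN(\bar W)=\eta$. Lemma~\ref{l:down}(i) then gives $|\bar W|\le3M/4$. By continuity, $\bar\cN(\bar W)=m(u-\bar W)=\eta$ on all of $I$. By comparison, $\bar W\le\bar w^+$ on $I$.

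Now let $W=\Psi(u)$, for the same $u$. By Proposition~\ref{p:transfer},
\[
\cN(W)=m(u-\bar W)+m(\bar W-W)\ge\eta-m\ell^{9/4}\ge0\qquad\text{on }I .
\]
Also $W(t_0)\ge M/6\ge w(t_0)$, by \eqref{e:apriori} with $\theta$ small. Hence $w\le W\le\bar W+\eta\le\bar w^++\eta$ on $I$.

\emph{Step 2: the two harmonic solutions have almost the same law.} By Girsanov's theorem and Pinsker's inequality, removing the forcing changes the law of $\bar\phi^\pm$ by $O(\eta\tau^{1/2})$ in total variation. Let $\rho_t$ be the law of the unforced solution at time $t_0+t$.

For a Langevin diffusion with invariant measure $\nu$ and Hessian at least $-A$, where $A\ge0$, one has $\mathrm{Ent}(\rho_1|\nu)\lesssim(1+A)\,W_2(\rho_0,\nu)^2$; see \cite{BGL01}. Here $A\lesssim\eps^{-1}$, and the Wasserstein distance refers to $L^2(\Lambda)$. Integration by parts gives
\[
\int\big(g\|\phi\|_{L^4}^4-\bar C_\eps\|\phi\|_{L^2}^2\big)\,d\bar\nu_\eps\le\eps^{-3},
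\]
so $W_2(\rho_0,\bar\nu_\eps)^2\lesssim\eps^{-2}$. By (F1), $\mathrm{Ent}(\rho_{\tau/4}|\bar\nu_\eps)\lesssim e^{-c\tau}\eps^{-3}$. It follows that the laws of $\bar\phi^\pm|_{[0,1]}$ are both within $\eta^{1/2}$, in total variation, of the law of the stationary harmonic solution.

\emph{Step 3: they are close.} Let $F^\pm(t)=\int_\Lambda\bar\phi^\pm(t)$ and $D=F^+-F^-$. By comparison, $D\ge0$. By \eqref{e:apriori} and Lemma~\ref{l:wick}, w.o.p.\ $|F^\pm|\le\eta^{-1/8}$ on $[0,1]$. Truncate $F^\pm$ at this level. By Step~2, the non-negative difference of the truncations has expectation $O(\eta^{3/8})$. Therefore $\int_0^1D\le\eta^{1/4}$ outside an event of probability $O(\eta^{1/8})$.

The stationary solution is reversible. By the forward--backward martingale decomposition \cite{LZ88}, the increments of its spatial mean are combinations of those of two Brownian motions of fixed variance. Its $C^{1/3}$ seminorm on $[0,1]$ thus has bounded moments. By Step~2, the $C^{1/3}$ seminorm of $D$ is at most $\eta^{-1/24}$ outside an event of probability $O(\eta^c)$. Interpolating between the two bounds, we get with probability $1-O(\eta^c)$ that
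\[
\sup_{[0,1]}D\lesssim\big(\eta^{-3/24}\,\eta^{1/4}\big)^{1/4}=\eta^{1/32}.
\]

\emph{Step 4: conclusion.} By \eqref{e:sandwich}, $\|w(t)-\bar w(t)\|_{L^1(\Lambda)}\le D(t)+\eta$. Interpolate this with \eqref{e:apriori}, for $\theta$ small compared with $\theta_1$. With probability $1-O(\eps^c)$, uniformly over $t\in[0,1]$,
\[
\|w(t)-\bar w(t)\|_{\mathcal C^{-1/2}}\lesssim\|w(t)-\bar w(t)\|_{L^6(\Lambda)}\lesssim\eps^c .
\]
Finally, Lemmas~\ref{l:wick} and~\ref{l:X} give $\|S_\lambda(X-\bar X)\|_\infty\prec\min(\lambda^{-1/2},\eps^c\lambda^{-C})$. Hence $\sup_t\|X(t)-\bar X(t)\|_{\mathcal C^{-1/2-\kappa}}\prec\eps^{c}$ for some $c=c(\kappa)>0$. Since $\phi-\bar\phi=(X-\bar X)+(w-\bar w)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Apply Theorem~\ref{t:main} with initial conditions of laws $\nu_\eps$ and $\bar\nu_\eps$, independent of the noise. Both solutions are then stationary, and their difference tends to zero in probability. The claim follows from (F2).
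\end{proof}

\end{document}
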